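# A Pieri rule for the symplectic and orthogonal flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial rule for multiplying an arbitrary Schubert class on a flag variety of type B, C or D by any special Schubert class. The rule holds in torus-equivariant cohomology, where it is manifestly Graham-positive. In ordinary cohomology of types B and C it counts increasing or decreasing chains in the Bruhat order. The proof uses Chern–Schwartz–MacPherson classes and a rigidity theorem, following an idea of Fan, Guo and Xiong.

## 1. Introduction

A Pieri rule for $G/B$ expands the product of an arbitrary Schubert class $\sigma_u$ with a special Schubert class pulled back from a Grassmannian of $k$-planes. There are two families of special classes. The *row classes* correspond to Chern classes of the tautological quotient bundle. The *column classes* correspond to Chern classes of the dual subbundle. A rule for $G/B$ also gives one for every $G/P$.

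In type A the rule is due to Lascoux–Schützenberger [LS] and Sottile [So], and equivariantly to Robinson [Ro]. It is now known even in equivariant quantum K-theory [FGLX, NNS]. To my knowledge, the best results in types B, C and D beyond Chevalley's formula are the following.

* **Both factors come from the same Grassmannian.** There are rules of Hiller–Boe [HB], Pragacz–Ratajski [PR] and Buch–Kresch–Tamvakis [BKT]. Li and Ravikumar [LR] gave an equivariant rule for row classes.
* **Arbitrary $u$, maximal $k$.** Bergeron and Sottile [BS] treated $k=n$ in ordinary cohomology of types $B_n$ and $C_n$.
* **Arbitrary $u$ and $k$.** Kirillov and Maeno [KM] posed the general "Pieri problem" and gave a partial, non-equivariant answer. Their formulas cover the elementary symmetric polynomials, and the complete symmetric polynomials of degree at most two. They also asked for an equivariant extension.

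**What is new.** We give a rule for all $u$, all $k$, and both families of special classes in every degree, in all three types, equivariantly (Theorem D). This includes the type D special classes that are not polynomials in the Chern classes of the two tautological bundles. The row rule is new already in ordinary cohomology (Theorem A and Corollary E).

**Method.** In type A, Fan, Guo and Xiong [FGX] work with Chern–Schwartz–MacPherson (CSM) classes, which are permuted by the Demazure–Lusztig operators. They multiply these by a single generating function, a ratio of two Chern polynomials. They then prove *rigidity*: each equivariant coefficient is the non-equivariant one times an explicit product.

We follow this plan with two changes. First, we use the permutation action to sort the first $k$ entries before every use of the Chevalley formula, which removes all its negative terms. This is akin to Knutson's descent-cycling [Kn]. Second, we prove rigidity geometrically, since the family of ratios used in [FGX] is no longer closed under divided differences.

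## 2. Statement of the results

### 2.1. Notation

Let $G$ be $SO_{2n+1}$, $Sp_{2n}$ or $SO_{2n}$ (type B, C or D). Write $[p]=\{1,\dots,p\}$. A *letter* is an element $a\in[2n]$, and $\bar a=2n+1-a$. Letters greater than $n$ are *barred*, and $\operatorname{bar}(S)$ is the number of barred letters in a set $S$.

The Weyl group $W$ consists of the permutations $v$ of $[2n]$ that commute with $a\mapsto\bar a$. In type D we also require $\nu(v):=\operatorname{bar}(v[n])$ to be even. Let $(a\,b)$ be the permutation exchanging $a\leftrightarrow b$ and $\bar a\leftrightarrow\bar b$. Then $s_i=(i\;\,i{+}1)$ for $i<n$. The reflection $s_n$ is $(n\;\bar n)$ in types B and C, and $(n{-}1\;\,\bar n)$ in type D.

The maximal torus $T$ acts on the basis vector $\mathbf e_a$ with weight $-t_a$, where $t_{\bar a}=-t_a$. We will use:

$$t_b-t_a\text{ is a sum of positive roots for } a<b,\text{ except for }(a,b)=(n,\bar n)\text{ in type D.}\tag{1}$$

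A polynomial in the simple roots with nonnegative coefficients is called *Graham-positive*.

We work in $H_T^*(G/B;\mathbb Q)$, where a class $f$ is determined by its restrictions $f|_v$ to the fixed points $v\in W$. Let $\sigma_v$ be the class of $\overline{B^-vB/B}$, and let $\zeta_v$ be the equivariant CSM class of the cell $B^-vB/B$. Let $\mathcal V_i$ be the tautological bundles and put $x_i=c_1^T((\mathcal V_i/\mathcal V_{i-1})^\vee)$, so that $x_i|_v=t_{v(i)}$. For a set $S$ of letters put

$$P_S(z)=\prod_{a\in S}(z-t_a).$$

Fix $k$ with $1\le k\le n$.

**Row classes.** Let $c_j$ be the shortest element of $W$ with $c_j(1)=j$. For $k<j\le 2n$ put

$$\rho_{k,j}=\sigma_{c_js_1s_2\cdots s_{k-1}},$$

omitting $(k,j)=(n,\bar n)$ in type D. These are the special classes of [BKT, LR]. Put $L_j=[j-1]$, except that $L_n=[n-1]\cup\{\bar n\}$ in type D.

**Column classes.** For $1\le j\le k$ put $\kappa_{k,j}=\sigma_{s_js_{j+1}\cdots s_k}$. Here $k\le n-1$ in types B and C, and $k\le n-2$ in type D.

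On the maximal isotropic Grassmannians the two families coincide. The second spinor variety in type D is covered by the diagram automorphism $n\leftrightarrow\bar n$.

### 2.2. The chain rule

In ordinary cohomology of type C, the row and column classes of degree $r$ are $h_r(x_1,\dots,x_k)$ and $e_r(x_1,\dots,x_k)$.

A *$k$-edge* from $v$ is a pair of letters $a<b$ such that

$$a\in v[k],\qquad b\notin v[k],\qquad \ell((a\,b)v)=\ell(v)+1.$$

It leads to $(a\,b)v$ and has *label* $a$. The pairs $(a,b)$ and $(\bar b,\bar a)$ may be two different edges with the same endpoints.

**Theorem A.** *In $H^*(Sp_{2n}/B)$, the coefficient of $\sigma_w$ in $\sigma_u\,h_r(x_1,\dots,x_k)$ is the number of chains of $r$ $k$-edges from $u$ to $w$ with strictly increasing labels. The same holds for $e_r(x_1,\dots,x_k)$ with strictly decreasing labels. In type B, both counts are multiplied by $2^{\nu(w)-\nu(u)}$.*

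For $k=n$ this is the symplectic rule of [BS].

### 2.3. Runs

The following objects work in all three types. A *state* is a pair $(v,A)$ with $v\in W$ and $A\subseteq v[k]$. If $A\neq\varnothing$, put $a=\min A$. There are three kinds of step *at $a$*:

* a **stop** leads to $(v,\;A\setminus\{a\})$;
* a **jump** to $b$ leads to $((a\,b)v,\;(a\,b)A)$;
* an **exit** to $b$ leads to $((a\,b)v,\;(a\,b)(A\setminus\{a\}))$.

Here $b$ is any letter with $b>a$ and $b\notin A$. In type D we also require $b\ne\bar a$.

A *run* $\gamma$ from $u$ to $w$ is a sequence of steps from $(u,u[k])$ to $(w,\varnothing)$. A *row run* has no exits, and a *column run* has no jumps. We write:

* $S(\gamma)$ for the set of letters at which steps are taken;
* $S_0(\gamma)$ for the set of letters at which stops are taken;
* $|\gamma|$ for the total number of jumps and exits;
* $m(\gamma)=2^{\#\{\text{jumps and exits with }b=\bar a\}}$ in type B, and $m(\gamma)=1$ in types C and D.

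The run is *reduced* if $\ell(w)=\ell(u)+|\gamma|$.

**Theorem B.** *In types B, C and D, as series in $z^{-1}$,*

$$\zeta_u\prod_{i=1}^k\frac{y+x_i}{z-x_i}=\sum_{w}\ \sum_{\gamma:\,u\to w} m(\gamma)\,\frac{\prod_{a\in S_0(\gamma)}(y+t_a)}{\prod_{a\in S(\gamma)}(z-t_a)}\;\zeta_w.\tag{2}$$

*The same identity holds with $\sigma$ in place of $\zeta$ if the sum is restricted to reduced runs.*

Let $H_u^w(z)$ be the coefficient of $\sigma_w$ in $\sigma_u\prod_{i\le k}(z-x_i)^{-1}$. Let $E_u^w(y)$ be its coefficient in $\sigma_u\prod_{i\le k}(y+x_i)$. Every run has $k$ stops and exits in total. So the coefficients of $y^k$ and of $z^{-k}$ in Theorem B give

$$H_u^w(z)=\sum_{\gamma\text{ row}}\frac{m(\gamma)}{P_{S(\gamma)}(z)},\qquad E_u^w(y)=\sum_{\gamma\text{ column}}m(\gamma)\,P_{\overline{S_0(\gamma)}}(y),\tag{3}$$

where both sums are over reduced runs from $u$ to $w$.

### 2.4. Rigidity

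For $u\le w$ put $\ell=\ell(w)-\ell(u)$ and

$$\Sigma=\bigcup_{u\le v\le w}v[k],\qquad \Delta=\bigcap_{u\le v\le w}v[k],\qquad D=\{i\le n: i,\bar i\in\Sigma\}.$$

Put $N=|\Sigma|-k-\ell$ and $N'=k-\ell-|\Delta|$. Let $c$ and $c'$ be the numbers of reduced row runs and reduced column runs from $u$ to $w$.

**Theorem C (rigidity).** *In types C and D,*

$$H_u^w(z)=\frac{c\,z^N}{\prod_{a\in\Sigma}(z-t_a)},\qquad E_u^w(y)=c'\,y^{N'}\prod_{a\in\Delta}(y+t_a).$$

*If $c\neq0$, then $N\ge0$, the integer $2^N$ divides $c$, and either $N=0$ or $N<|D|$. In type D, if $c\ne0$ and $N=0$, then $D=\varnothing$.*

The powers of $z$ and $y$ have no counterpart in type A. The formulas for type B follow from those for type C by (7) below.

### 2.5. The equivariant Pieri rule

For sets of letters $S$ and $L$, list $S\setminus L=\{b_1,\dots,b_p\}$ and $L\setminus S=\{a_1,\dots,a_q\}$ in any order. Put $d=q-p+1$ and

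$$\langle S\,|\,L\rangle=\sum_{1\le i_1\le\dots\le i_d\le p}\ \prod_{h=1}^d\bigl(t_{b_{i_h}}-t_{a_{i_h+h-1}}\bigr).\tag{4}$$

This is $1$ if $d=0$, and we define it to be $0$ if $d<0$. By Lemma 3 below, it does not depend on the orders chosen.

**Theorem D (Pieri rule).** *Let $u,w\in W$. In (i) and (ii), sum over reduced runs from $u$ to $w$.*

*(i) The coefficient of $\sigma_w$ in $\sigma_u\,\kappa_{k,j}$ is*

$$\sum_{\gamma\text{ column}}m(\gamma)\,\big\langle\,\overline{[j]}\;\big|\;\overline{S_0(\gamma)}\,\big\rangle .$$

*(ii) In types B and C, and in type D with $j<n$, the coefficient of $\sigma_w$ in $\sigma_u\,\rho_{k,j}$ is*

$$\varepsilon\sum_{\gamma\text{ row}}m(\gamma)\,\langle S(\gamma)\,|\,L_j\rangle .$$

*Here $\varepsilon=\frac12$ in type B with $j>n$, and $\varepsilon=1$ otherwise.*

*(iii) In type D with $j\ge n$, the coefficient of $\sigma_w$ in $\sigma_u\,\rho_{k,j}$ is zero unless $u\le w$ and $c\neq0$. Assume these two conditions.*

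* *If $N\ge1$, the coefficient is*
$$\frac{c}{2^N}\sum_K\langle \Sigma\setminus K\,|\,L_j\rangle.$$
*Here $K$ runs over the $2^{N-1}$ sets obtained by choosing one of $i,\bar i$ for each of the $N-1$ smallest $i\in D$.*
* *If $N=0$, the coefficient is $c\,\phi_j[\Sigma]$, in the notation of §7. The factor $\phi_j[\Sigma]$ is zero or, up to the diagram automorphism, the restriction of an explicit Schubert class to a fixed point. It is therefore given by Billey's positive formula (F2).*

*Each factor in (4) that occurs in these formulas is a sum of positive roots. In (iii) with $j\in\{n,\bar n\}$, this holds provided that $j$ is listed first among the $b_i$ and $\bar j$ last among the $a_i$, whenever they occur.*

**Corollary E.** *In ordinary cohomology, let $r$ be the degree of the special class. The coefficients in cases (i) and (ii) are $\sum m(\gamma)$ and $\varepsilon\sum m(\gamma)$, summed over the reduced column runs, respectively row runs, with $|\gamma|=r$. In case (iii), the coefficient is the number of reduced row runs with $|\gamma|=r$ for which*

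$$\operatorname{bar}(S(\gamma))+\operatorname{bar}(L_j)\ \text{ is odd}.$$

*If the word "reduced" is omitted, these formulas give the coefficient of $\zeta_w$ in the product of $\zeta_u$ with the special class.*

## 3. Facts used

For a weight $\lambda$, let $x(\lambda)$ be the class with $x(\lambda)|_v=-v\lambda$. Define operators, linear over $\mathbb Q[t]$, by

$$(s_if)|_v=f|_{vs_i},\qquad \partial_i=\frac{1-s_i}{x(\alpha_i)},\qquad \mathcal T_i=\partial_i-s_i .$$

We use the following published results, valid in every Lie type.

**(F1)** The $\sigma_v$ form a $\mathbb Q[t]$-basis. The class $\partial_i\sigma_v$ is $\sigma_{vs_i}$ if $vs_i<v$, and $0$ otherwise. The $x_i$ generate the ring over $\mathbb Q[t]$. See [AF].

**(F2)** Fix a reduced word $w=s_{i_1}\cdots s_{i_l}$ and put $\beta_h=s_{i_1}\cdots s_{i_{h-1}}\alpha_{i_h}$. Then $\sigma_v|_w=\sum_J\prod_{h\in J}\beta_h$, where $J$ runs over the subwords that are reduced words for $v$. See [Bi].

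**(F3)** The coefficient of $\sigma_w$ in $\sigma_uf$ is $\int_Rf$, where $R=\overline{B^-uB/B}\cap\overline{BwB/B}$. This Richardson variety is empty unless $u\le w$. In that case it is irreducible of dimension $\ell(w)-\ell(u)$, and its fixed points are the $v$ with $u\le v\le w$. See [Ri, AF].

**(F4)** We have $\mathcal T_i\zeta_v=\zeta_{vs_i}$ for all $v$ and $i$. Also, $\zeta_v$ equals $\sigma_v$ plus terms of higher degree. See [AM, AMSS].

We also need the CSM Chevalley formula [AMSS, Su]:

$$x(\lambda)\,\zeta_v=-v\lambda\cdot\zeta_v+\sum_{\beta>0,\ v\beta>0}\langle\lambda,\beta^\vee\rangle\,\zeta_{vs_\beta}.$$

It follows from (F4) by downward induction from the point class $\zeta_{w_0}$, using $x(\lambda)\mathcal T_i=\mathcal T_i\,x(s_i\lambda)+\langle\lambda,\alpha_i^\vee\rangle$. For $p\le n$ it reads

$$x_p\,\zeta_v=t_{v(p)}\zeta_v+\sum_{\substack{p<q\le2n\\ v(p)<v(q)}}m_{pq}\,\zeta_{v\cdot(p\,q)}-\sum_{\substack{q<p\\ v(q)<v(p)}}\zeta_{v\cdot(q\,p)}.\tag{5}$$

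Here $m_{pq}=1$ for $q\neq\bar p$, and $m_{p\bar p}=2,1,0$ in types B, C, D respectively.

## 4. Proof of Theorem B

**Lemma 1.** *After a step at $a$, every letter of the new set $A$ exceeds $a$. Hence there are finitely many runs, and the steps of a run are taken at distinct letters.*

*Proof.* This is clear for a stop. Consider a jump or exit to $b$. We have $b\notin A$, and $\bar a\notin A$ because $A\subseteq v[k]$. So the only letters of $A$ that $(a\,b)$ can move are $a$ and $\bar b$. They go to $b>a$ and $\bar a>\bar b$. ∎

**The CSM identity.** Put $\Gamma_p=\prod_{i\le p}(y+x_i)/(z-x_i)$. For $\pi$ in $S_k=\langle s_1,\dots,s_{k-1}\rangle$, let $R_\pi$ be the linear operator $\zeta_v\mapsto\zeta_{v\pi}$. By (F4), $R_{s_i}=\mathcal T_i$. The operator $\mathcal T_i$ commutes with multiplication by $s_i$-invariant classes. So $R_\pi$ commutes with multiplication by $\Gamma_p$ whenever $\pi\in S_p\times S_{k-p}$.

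Given a state $(v,A)$ with $|A|=p$, choose $\pi\in S_k$ with $v\pi[p]=A$, and define

$$\Phi(v,A)=R_{\pi^{-1}}\bigl(\Gamma_p\,\zeta_{v\pi}\bigr).$$

Two choices of $\pi$ differ by right multiplication by an element of $S_p\times S_{k-p}$. Hence $\Phi(v,A)$ does not depend on the choice. In particular,

$$\Phi(u,u[k])=\Gamma_k\,\zeta_u,\qquad \Phi(w,\varnothing)=\zeta_w .$$

Suppose $p\ge1$ and let $a=\min A$. Choose $\pi$ so that, in addition, $v\pi(p)=a$. Then the negative sum in (5) for $v\pi$ is empty, and

$$x_p\,\zeta_{v\pi}=t_a\,\zeta_{v\pi}+\sum_{b>a,\ b\notin A}m_{ab}\,\zeta_{(a\,b)v\pi}.$$

Substitute this into both sides of the identity

$$\Gamma_p\,(z-x_p)\,\zeta_{v\pi}=\Gamma_{p-1}\,(y+x_p)\,\zeta_{v\pi}$$

and apply $R_{\pi^{-1}}$. Since $v\pi[p]=A$ and $v\pi[p-1]=A\setminus\{a\}$, we obtain

$$\begin{aligned}(z-t_a)\,\Phi(v,A)={}&(y+t_a)\,\Phi(v,A\setminus\{a\})\\&+\sum_{b>a,\ b\notin A}m_{ab}\Bigl[\Phi\bigl((a\,b)v,(a\,b)A\bigr)+\Phi\bigl((a\,b)v,(a\,b)(A\setminus\{a\})\bigr)\Bigr].\end{aligned}\tag{6}$$

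The terms on the right are exactly the stop, the jumps and the exits at $a$. By Lemma 1, iteration of (6) terminates, and it gives (2).

**The Schubert identity.** The coefficient of a fixed monomial in $y,z^{-1}$ in $\Gamma_k$ is a homogeneous class $f$, say of degree $d$. We have $|S(\gamma)|-|S_0(\gamma)|=|\gamma|$. So a run $\gamma$ contributes to the expansion of $f\zeta_u$ a homogeneous polynomial in $t$ of degree $d-|\gamma|$.

Write $f\zeta_u=\sum_{w,e}C_{w,e}\,\zeta_w$, with $C_{w,e}\in\mathbb Q[t]$ homogeneous of degree $e$. If some $C_{w,e}$ is nonzero, let $d_0$ be the least value of $e+\ell(w)$ among the nonzero terms. By (F1) and (F4), the right side has a nonzero component of degree $d_0$. Hence $d_0\ge d+\ell(u)$. Comparing components of degree $d+\ell(u)$ now gives

$$f\sigma_u=\sum_{e+\ell(w)=d+\ell(u)}C_{w,e}\,\sigma_w .$$

This retains exactly the reduced runs. ∎

## 5. Proof of Theorem A

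Types B and C have the same Weyl group and the same runs. Every reduced word for $v$ contains $s_n$ exactly $\nu(v)$ times. So (F2) gives the well-known relation

$$\sigma_v^{C}=2^{\nu(v)}\sigma_v^{B}\tag{7}$$

between the classes, viewed as functions on $W$. The $x_i$ are the same functions in both types. Thus it suffices to treat type C. By (3) at $t=0$, the coefficient for $h_r$ is the number of reduced row runs with $r$ jumps.

**Step 1: reduced row runs have no crossing jumps.** Suppose $a\in v[k]$ and $a<b$. Call the pair $(a,b)$ *crossing* if

$$b\ne\bar a,\qquad \bar b\in v[n],\qquad a\le n<b .$$

The passage from $v$ to $(a\,b)v$ changes $v[n]$ in one of three ways.

* If $b=\bar a$, it replaces $a$ by $\bar a$, and $\nu$ increases by $1$.
* If $b\in v[n]$, it leaves $v[n]$ unchanged.
* Otherwise it replaces $\{a,\bar b\}$ by $\{b,\bar a\}$. Then $\nu$ increases by $2$ if the pair is crossing, and is unchanged if not.

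So if a row run $\gamma$ from $u$ to $w$ has $\chi(\gamma)$ crossing jumps, its multiplicity in type B is $2^{\nu(w)-\nu(u)-2\chi(\gamma)}$. Compare (3) at $t=0$ in the two types, using (7):

$$\sum_\gamma 2^{\nu(w)-\nu(u)-2\chi(\gamma)}=2^{\nu(w)-\nu(u)}\sum_\gamma1 .$$

Both sums are over the reduced row runs from $u$ to $w$. Hence $\chi(\gamma)=0$ for each of them.

**Step 2: the set $A$ is determined by $v$.** Consider a sequence of stops and non-crossing jumps starting at $(u,u[k])$. We claim that after the step at $a$, the state $(v,A)$ satisfies

$$A=\{a'\in v[k]:a'>a\}.\tag{8}$$

By induction, before that step $A$ consists of the letters of $v[k]$ that are at least $a$. So the claim is clear for a stop.

For a jump to $b$, Lemma 1 shows that the letters of $A$ go to letters greater than $a$. It remains to check that the letters of $v[k]$ smaller than $a$ stay smaller than $a$. The only such letter that can move is $\bar b$. If $\bar b\in v[k]$ and $\bar b<a<b$, then $b$ is barred. Since the jump is not crossing, $a$ is barred too. So $\bar b$ moves to $\bar a<a$. This proves (8).

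**Step 3: the bijection.** By Steps 1 and 2, each jump of a reduced row run has $a\in v[k]$ and $b\notin v[k]$. Thus $v^{-1}(a)<v^{-1}(b)$, and the jump increases length. Since the run is reduced, every jump increases length by exactly one. So the jumps form a chain of $k$-edges, and its labels increase by Lemma 1.

Conversely, take a chain of $k$-edges with increasing labels. A Bruhat cover changes $\nu$ by at most one, by the subword property. So no edge is crossing. By (8), each label belongs to the set $A$ obtained after the preceding jump. Take stops until that label is the minimum of $A$, and then jump along the edge. After the last edge, finish with stops. This is the unique row run with the given jumps, and it is reduced. The rule for $h_r$ follows.

**Step 4: inversion.** Let $U_a$ be the linear operator sending $\sigma_v$ to the sum of the classes at the ends of the $k$-edges from $v$ with label $a$. We have shown that, as operators,

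$$\sum_r q^rh_r=(1+qU_{2n})\cdots(1+qU_1).$$

An edge with label $a$ removes $a$ from $v[k]$, so $U_a^2=0$. Taking inverses gives

$$\sum_r(-q)^re_r=(1-qU_1)\cdots(1-qU_{2n}).$$

This is the rule for $e_r$. ∎

## 6. Proof of Theorem C

We push a tautological bundle over a Richardson variety forward to the ambient vector space. This device goes back to Hodge and is used in [BS, BKT, LR]. Those papers determine equations for the image. Here we need only that the image is irreducible and stable under the torus.

Let $G$ be of type C or D, and let $V=\mathbb C^{2n}$ have coordinates $\xi_a$. Let $T'=T\times\mathbb C^*$, where the second factor acts on $V$ by scalars, with weight $z$. Then $\mathbf e_a$ has weight $z-t_a$.

**Lemma 2.** *Let $Z\subseteq V$ be closed, irreducible and $T'$-stable. Let $\Sigma_Z$ be the set of letters $a$ such that $\xi_a$ is not identically zero on $Z$. Put $D_Z=\{i\le n:i,\bar i\in\Sigma_Z\}$ and $M=|\Sigma_Z|-\dim Z$. Then*

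$$[Z]_{T'}=\delta\,(2z)^M\prod_{a\notin\Sigma_Z}(z-t_a)$$

*for a positive integer $\delta$. Moreover, $M=0$ or $M<|D_Z|$.*

*Proof.* Consider the map

$$\mu:\mathbb C^{\Sigma_Z}\to\mathbb C^{D_Z},\qquad \xi\mapsto(\xi_i\xi_{\bar i})_{i\in D_Z}.$$

It is flat, being a product of flat maps. Let $Y$ be the closure of $\mu(Z)$. This is an irreducible cone.

Since $Z$ is irreducible, it meets the open torus $(\mathbb C^*)^{\Sigma_Z}$. On this torus the fibres of $\mu$ are exactly the $T$-orbits. As $Z$ is $T$-stable, it follows that $\dim Z=\dim Y+|\Sigma_Z|-|D_Z|$. So $Y$ has codimension $M$.

By flatness, every component of $\mu^{-1}(Y)$ dominates $Y$. The variety $Y$ meets $(\mathbb C^*)^{D_Z}$, and over this open set $\mu$ is a trivial bundle with smooth irreducible fibre. Hence $\mu^{-1}(Y)$ is irreducible and generically reduced. It contains $Z$ and has the same dimension. So $[Z]=\mu^*[Y]$ in $\mathbb C^{\Sigma_Z}$.

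The torus $T'$ acts on $\mathbb C^{D_Z}$ by scalars, with weight $2z$. Thus $[Y]=\deg(Y)\,(2z)^M$. Pushing forward to $V$ gives the formula.

If $D_Z=\varnothing$, then $M=0$. Otherwise $Y$ is a nonzero cone, so $M<|D_Z|$. ∎

Now let $R$ be the Richardson variety of $u\le w$. Let $p\in\{k,2n-k\}$, where $\mathcal V_{2n-k}$ means $\mathcal V_k^\perp$. Let $\mathcal E\subseteq R\times V$ be the total space of $\mathcal V_p|_R$. The projection $\psi:\mathcal E\to V$ is proper. Its image $Z$ is closed, irreducible and $T'$-stable.

The class of $\mathcal E$ in $R\times V$ is the Euler class of $V/\mathcal V_p$. By (F3),

$$\psi_*[\mathcal E]=\begin{cases}P_{[2n]}(z)\,H_u^w(z)&\text{for }p=k,\\ E_u^w(z)&\text{for }p=2n-k.\end{cases}\tag{9}$$

The left side is zero if $\dim Z<p+\ell$. Otherwise it is a positive integer multiple of $[Z]$.

We next show that

$$\Sigma_Z=\bigcup_{u\le v\le w}v[p].$$

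The inclusion $\supseteq$ comes from the fibres of $\mathcal E$ over the fixed points of $R$. Conversely, suppose $\xi\in Z$ and $\xi_a\ne0$. Apply the element of $T$ that scales $\mathbf e_a$ by $\tau$, scales $\mathbf e_{\bar a}$ by $\tau^{-1}$, and fixes the other basis vectors. Divide by $\tau\xi_a$ and let $\tau\to\infty$. This shows that $\mathbf e_a\in Z$. The set of flags in $R$ with $\mathbf e_a\in V_p$ is therefore nonempty, projective and $T$-stable. It contains a fixed point $v$, and then $a\in v[p]$.

For $p=k$ we get $\Sigma_Z=\Sigma$. For $p=2n-k$, the complement of $\Sigma_Z$ is $\overline\Delta$. When $\dim Z=p+\ell$, the exponent $M$ is accordingly $N$ or $N'$.

Lemma 2 and (9) now give the two formulas of Theorem C up to constant factors, which may be zero. Setting $t=0$ in (3) identifies these constants as $c$ and $c'$. Lemma 2 also gives the stated divisibility and the bounds on $N$.

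Finally, suppose that $G$ has type D, that $c\ne0$ and that $N=0$. For $p=k$ we then have $Z=\mathbb C^\Sigma$. Every vector of $Z$ is isotropic, so $\Sigma$ contains no pair $i,\bar i$. ∎

## 7. Proof of Theorem D and Corollary E

For a function $\phi(z)$ and a set $S$ of letters, define the divided difference

$$\phi[S]=\sum_{a\in S}\frac{\phi(t_a)}{\prod_{b\in S\setminus\{a\}}(t_a-t_b)}=\sum_{a\in[2n]}\phi(t_a)\operatorname*{Res}_{z=t_a}\frac1{P_S(z)} .$$

Define

$$\phi_j(z)=\begin{cases}P_{L_j}(z)/(2z)&\text{in type D with }j\ge n,\\ \varepsilon\,P_{L_j}(z)&\text{otherwise.}\end{cases}$$

The next two lemmas are standard. We include proofs to fix the conventions.

**Lemma 3.** $P_L[S]=\langle S\,|\,L\rangle$.

*Proof.* The left side is the coefficient of $z^{-1}$ in the expansion of $P_L/P_S$ at infinity. So letters common to $S$ and $L$ may be cancelled. The claim is then clear if $d\le0$ or $p=0$. Otherwise write

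$$z-t_{a_q}=(z-t_{b_p})+(t_{b_p}-t_{a_q})$$

in the numerator. By induction on $q$, the two summands give the terms of (4) with $i_d<p$ and with $i_d=p$. ∎

**Lemma 4.** *For every $v\in W$:*

*(a) $(\partial_{p-1}\cdots\partial_1\sigma_{c_j})|_v=\phi_j[\,v[p]\,]$ for $p\le n$. In particular, $\rho_{k,j}|_v=\phi_j[\,v[k]\,]$.*

*(b) $\kappa_{k,j}=E[\,\overline{[j]}\,]$, where $E(y)=\prod_{i\le k}(y+x_i)$.*

*Proof.* (a) The class $\sigma_{c_j}$ is pulled back from the variety of isotropic lines. This is a projective space in type C, and a quadric of class $2x_1$ in types B and D. The hyperplane $\xi_a=0$ has class $x_1-t_a$. There are three cases.

* In type C, in type B with $j\le n$, and in type D with $j<n$, the Schubert variety is the reduced, proper intersection with the hyperplanes $\xi_a=0$ for $a\in L_j$. Its class is $P_{L_j}(x_1)$.
* In type D with $j\ge n$, these hyperplanes cut out a linear space inside the quadric. Its class in the quadric, multiplied by $2x_1$, is $P_{L_j}(x_1)$.
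* In type B with $j>n$, the Schubert variety is again a linear space, on which the coordinate of weight zero also vanishes. Its class, multiplied by $2x_1$, is $x_1P_{L_j}(x_1)$.

So $\sigma_{c_j}|_v=\phi_j(t_{v(1)})$ in all cases. The first statement follows from the usual recursion for divided differences. The second follows from (F1), since $c_j$ has a reduced word ending in $s_{k-1}\cdots s_1$.

(b) Put $v_0=s_j\cdots s_k$ and $f=E[\,\overline{[j]}\,]$. The class $f$ is homogeneous of degree $k-j+1=\ell(v_0)$. It vanishes at $v$ if $[j]\subseteq v[k]$.

If $[j]\not\subseteq v[k]$, then $v$ sends some letter greater than $k$ to a letter at most $j$. So every word for $v$ contains the subword $s_j\cdots s_k$. Hence $f$ vanishes at every $v\ne v_0$ of length at most $\ell(v_0)$.

Since $v_0[k]=[k+1]\setminus\{j\}$, we also have

$$f|_{v_0}=\prod_{j<i\le k+1}(t_i-t_j)=\sigma_{v_0}|_{v_0}.$$

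By (F1) and the triangularity of restrictions in (F2), these properties force $f=\sigma_{v_0}$. ∎

**Proof of Theorem D.** For (i), take the divided difference of the formula for $E_u^w(y)$ in (3) at the set $\overline{[j]}$, and apply Lemmas 4(b) and 3.

For row classes, Lemma 4(a) gives the following identity over $\mathbb Q(t)$, as one checks at each fixed point:

$$\rho_{k,j}=\sum_{a\in[2n]}\phi_j(t_a)\operatorname*{Res}_{z=t_a}\ \prod_{i\le k}\frac1{z-x_i}.$$

So the coefficient of $\sigma_w$ in $\sigma_u\rho_{k,j}$ is

$$\sum_a\phi_j(t_a)\operatorname*{Res}_{z=t_a}H_u^w(z)=\sum_{\gamma\text{ row, reduced}}m(\gamma)\,\phi_j[S(\gamma)].\tag{10}$$

With Lemma 3, this proves (ii).

The factors occurring in (i) are $t_{\bar a}-t_{\bar b}=t_b-t_a$ with $a\le j<b$. Those in (ii) are $t_b-t_a$ with $a<j\le b$. In type D we have $a<n$ in both cases. So all these factors are sums of positive roots, by (1).

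For (iii), the vanishing follows from (F3) and (10). If $c\neq0$, insert Theorem C into the left side of (10). The coefficient becomes $c\,(z^N\phi_j)[\Sigma]$.

Suppose $N=0$. Then $\Sigma$ contains no pair $i,\bar i$, so $p=|\Sigma|\le n$. If $\Sigma=v[p]$ for some $v\in W$, then

$$\phi_j[\Sigma]=(\partial_{p-1}\cdots\partial_1\sigma_{c_j})|_v$$

by Lemma 4(a). The class on the right is $\sigma_{c_js_1\cdots s_{p-1}}$ or zero, by (F1). Such a $v$ exists unless $p=n$ and $\operatorname{bar}(\Sigma)$ is odd. In that case first apply the diagram automorphism $n\leftrightarrow\bar n$. It permutes the simple roots, exchanges $\phi_n$ with $\phi_{\bar n}$, and fixes the other $\phi_j$.

Suppose $N\ge1$. Then $z^N\phi_j=2^{-N}(2z)^{N-1}P_{L_j}$. As in [LR], write $2z=(z-t_i)+(z-t_{\bar i})$ for each of the $N-1$ smallest $i\in D$. This gives

$$\frac{(2z)^{N-1}}{P_\Sigma(z)}=\sum_K\frac1{P_{\Sigma\setminus K}(z)},$$

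and the stated formula follows from Lemma 3.

It remains to check positivity for $N\ge1$. Each factor is $t_b-t_a$ with $a\in L_j$ and $b\notin L_j$. By (1), it is a sum of positive roots unless $j\in\{n,\bar n\}$ and $(b,a)=(j,\bar j)$. With the prescribed orders, this exceptional factor is $t_{b_1}-t_{a_q}$. It can occur in (4) only with $i_h=1$ and $h=q$. Since $h\le d=q-p+1$, that requires $p=1$.

However, $|D|\ge N+1$, so $\Sigma\setminus K$ contains at least two pairs $i,\bar i$. One of them has $i<n$. Then $\bar i\notin L_j$ and $\bar i\ne j$. So $p\ge2$ whenever $j$ is among the $b_i$, and the exceptional factor never occurs. ∎

**Proof of Corollary E.** In (i) and in (10), the term of a run $\gamma$ is homogeneous in $t$ of degree $r-|\gamma|$. The total is a polynomial. So its value at $t=0$ is the sum of the terms with $|\gamma|=r$. In cases (i) and (ii), the brackets in these terms equal $1$.

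In case (iii), $|\gamma|=r$ means that $S=S(\gamma)$ has the same size as $L=L_j$. The finite residues of $P_L/(2zP_S)$ then sum to $\frac12$. Removing the residue at $z=0$ gives

$$\phi_j[S]=\frac12\left(1-\frac{\prod_{a\in L}t_a}{\prod_{a\in S}t_a}\right).$$

The sum of these Laurent polynomials over $\gamma$ is a constant, so we may evaluate it at $t_1=\dots=t_n=1$. There a term equals $1$ if $\operatorname{bar}(S)+\operatorname{bar}(L)$ is odd, and $0$ otherwise.

For CSM classes, formulas (i) and (10) follow from (2) in the same way, with all runs allowed. The coefficients are again polynomials in $t$, by (F1) and (5). So the same argument applies. ∎

## 8. Examples and scope

We write $v$ as $v(1)\cdots v(n)$.

**Type $C_3$.** Take $k=2$ and $u=21\bar3$. This class is not pulled back from any Grassmannian. The increasing chains of length two from $u$ are as follows.

| First label | Middle element | Second label and endpoint |
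|---|---|---|
| $1$ | $2\bar31$ | $2:\ 3\bar21$;  $\bar3:\ 3\bar21$;  $\bar3:\ 2\bar13$ |
| $1$ | $23\bar1$ | $3:\ 2\bar13$;  $3:\ 2\bar3\bar1$ |
| $2$ | $\bar312$ | $\bar3:\ \bar213$ |
| $2$ | $31\bar2$ | $3:\ \bar213$;  $3:\ \bar31\bar2$ |

By Theorem A,

$$\sigma_{21\bar3}\,\sigma_{s_3s_2}=2\sigma_{3\bar21}+2\sigma_{2\bar13}+2\sigma_{\bar213}+\sigma_{2\bar3\bar1}+\sigma_{\bar31\bar2}.$$

**Type $D_3$.** Take $k=3$, $u=132$ and $w=3\bar2\bar1$. There are two reduced row runs:

$$132\to1\bar2\bar3\to3\bar2\bar1,\qquad S=\{1,2,\bar3,\bar2,\bar1\},$$
$$132\to\bar23\bar1\to3\bar2\bar1,\qquad S=\{1,2,3,\bar2,\bar1\}.$$

The lengths along the second run are $1,4,3$. So in type D a reduced run need not be a Bruhat chain. The two weights add up to $H_u^w=2z/P_{[6]}(z)$, as Theorem C predicts with $N=1$. For $\rho_{3,\bar1}=\sigma_{s_1s_3}$, only the first run passes the parity test of Corollary E. The coefficient is therefore $1$, in agreement with Chevalley's formula for the divisor $\sigma_u$.

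**Scope.** Kirillov and Maeno phrase their problem in terms of elements with a unique reduced word. In types B, C and D these all index special classes, apart from the following elements of length three: $s_ns_{n-1}s_n$ in types B and C, and $s_ns_{n-2}s_{n-1}$ and its inverse in type D. We do not treat those elements.

The rules of [BS, BKT] have powers of two as coefficients. This suggests that $c=2^N$ whenever $c\neq0$. We have proved only that $2^N$ divides $c$, and none of the rules above depends on equality.

## References

* [AF] D. Anderson, W. Fulton, *Equivariant Cohomology in Algebraic Geometry*, Cambridge University Press, 2024.
* [AM] P. Aluffi, L. Mihalcea, Chern–Schwartz–MacPherson classes for Schubert cells in flag manifolds, *Compos. Math.* 152 (2016).
* [AMSS] P. Aluffi, L. Mihalcea, J. Schürmann, C. Su, Shadows of characteristic cycles, Verma modules, and positivity of Chern–Schwartz–MacPherson classes of Schubert cells, *Duke Math. J.* 172 (2023).
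* [Bi] S. Billey, Kostant polynomials and the cohomology ring for $G/B$, *Duke Math. J.* 96 (1999).
* [BKT] A. Buch, A. Kresch, H. Tamvakis, Quantum Pieri rules for isotropic Grassmannians, *Invent. Math.* 178 (2009).
* [BS] N. Bergeron, F. Sottile, A Pieri-type formula for isotropic flag manifolds, *Trans. Amer. Math. Soc.* 354 (2002).
* [FGLX] N. Fan, P. Guo, C. Li, R. Xiong, Schubert calculus in the eye of the storm, arXiv:2611.25956.
* [FGX] N. Fan, P. Guo, R. Xiong, Pieri and Murnaghan–Nakayama type rules for Chern classes of Schubert cells, arXiv preprint, November 2022.
* [HB] H. Hiller, B. Boe, Pieri formula for $SO_{2n+1}/U_n$ and $Sp_n/U_n$, *Adv. Math.* 62 (1986).
* [KM] A. N. Kirillov, T. Maeno, Noncommutative algebras related with Schubert calculus on Coxeter groups, arXiv:math/0310068.
* [Kn] A. Knutson, Descent-cycling in Schubert calculus, *Experiment. Math.* 10 (2001).
* [LR] C. Li, V. Ravikumar, Equivariant Pieri rules for isotropic Grassmannians, arXiv:1406.4680.
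* [LS] A. Lascoux, M.-P. Schützenberger, Polynômes de Schubert, *C. R. Acad. Sci. Paris* 294 (1982).
* [NNS] S. Naito, K. Nguyen Duc, D. Sagaki, Pieri formula for the torus-equivariant quantum $K$-theory of flag manifolds of type $A$, arXiv:2611.29505.
* [PR] P. Pragacz, J. Ratajski, A Pieri-type theorem for Lagrangian and odd orthogonal Grassmannians, *J. Reine Angew. Math.* 476 (1996); A Pieri-type formula for even orthogonal Grassmannians, *Fund. Math.* 178 (2003).
* [Ri] R. W. Richardson, Intersections of double cosets in algebraic groups, *Indag. Math.* 3 (1992).
* [Ro] S. Robinson, A Pieri-type formula for $H_T^*(SL_n(\mathbb C)/B)$, *J. Algebra* 249 (2002).
* [So] F. Sottile, Pieri's formula for flag manifolds and Schubert polynomials, *Ann. Inst. Fourier* 46 (1996).
* [Su] C. Su, Equivariant quantum cohomology of cotangent bundle of $G/P$, *Adv. Math.* 289 (2016).
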